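\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\De}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\CO}{\mathrm{CO}}
\newcommand{\co}{\mathfrak{c}}
\newcommand{\Kh}{\widehat{K}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{The Teichm\"uller--Wittich--Belinskii Theorem\\ in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study homeomorphisms $f$ of the unit ball in $\R^n$, $n\ge 3$, whose inner
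dilatation $K$ satisfies
\[
\int_{|x|<1}\frac{K(x)-1}{|x|^n}\,dx<\infty .
\]
We prove that $f$ is differentiable at the origin and that its derivative there
is an invertible conformal matrix. The dilatation need not be bounded. This extends
the planar theorem of Teichm\"uller, Wittich, Belinskii, and Lehto to all
dimensions. Under a weaker, quadratic condition we obtain an asymptotic formula
for $f$ in terms of a linear differential equation in the conformal group, and
with it a necessary and sufficient condition for conformality. As applications,
we show that $K$-quasispheres have dimension at most $n-1+C(K-1)^2$ and that a
square Dini condition makes them rectifiable.
\end{abstract}

\section{Introduction}

Let $\Omega$ be a domain in $\R^n$, where $n\ge3$. We denote by $\F(\Omega)$ the
class of homeomorphisms $f$ of $\Omega$ onto a domain in $\R^n$ whose inverse $g$
belongs to $W^{1,n}_{\mathrm{loc}}$ and satisfies $\det Dg>0$ almost everywhere.
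Such a mapping is differentiable almost everywhere, and its \emph{inner dilatation} is
\[
K(x)=\|Df(x)^{-1}\|^n\det Df(x),
\]
where $\|\cdot\|$ is the operator norm. The class $\F(\Omega)$ contains the
sense-preserving quasiconformal mappings. By \cite{AIMO}, it also contains every
homeomorphism in $W^{1,n}_{\mathrm{loc}}$ with almost everywhere positive Jacobian and
locally integrable $K$.

Let $\CO$ be the group of positive multiples of matrices in $\mathrm{SO}(n)$. We
call $f$ \emph{conformal at} $0$ if it is differentiable there and $Df(0)\in\CO$.
Write $B_r$ for the open ball of radius $r$ about the origin. Our aim is to
decide whether conformality at $0$ follows from
\begin{equation}\label{eq:TW}
\int_{B_1}\frac{K(x)-1}{|x|^n}\,dx<\infty .
\end{equation}
In the plane, Teichm\"uller \cite{T} and Wittich \cite{W} deduced from
\eqref{eq:TW} that $|f(x)-f(0)|/|x|$ has a finite positive limit. Belinskii
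\cite{B} showed that the rotation converges too, and Lehto \cite{L} treated
unbounded $K$. In space, Reshetnyak \cite{R} proved conformality under the
stronger assumption that $\esssup_{B_r}(K-1)$ satisfies a Dini condition.
Bishop, Gutlyanskii, Martio, and Vuorinen \cite{BGMV} obtained the limit of
$|f(x)-f(0)|/|x|$ from \eqref{eq:TW} when $K$ is bounded. Their modulus estimates do
not control the rotation. To our knowledge, Belinskii's part of the theorem has
remained open for $n\ge3$, even for quasiconformal mappings.

In Section~\ref{s:summable}, we settle this question.

\begin{theorem}\label{t:twb}
If $f\in\F(B_1)$ satisfies \eqref{eq:TW}, then $f$ is conformal at $0$.
\end{theorem}

\noindent
The theorem also covers nonconstant quasiregular mappings, since by \cite{GMRV}
these are injective near $0$ when \eqref{eq:TW} holds.

To state a more precise result, we use the matrix norm
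$|X|=(n^{-1}\tr X^TX)^{1/2}$, for which $|I|=1$, and put
\[
\Kh=|(Df)^{-1}|^n\det Df,\qquad
M=\frac12\biggl(\frac{Df^TDf}{|Df|^2}-I\biggr).
\]
The matrix $M$ is symmetric and trace-free. Expressing these quantities through the
singular values of $Df$, one finds that
\begin{equation}\label{eq:compare}
\begin{gathered}
1\le\Kh\le K,\qquad |M|\le C\min\{1,\,K-1\},\qquad |M|^2\le C(\Kh-1),\\
\Kh-1\le C(K-1)^2\quad\text{where } K\le2 .
\end{gathered}
\end{equation}
Here and below, $C$ and the constants in $O(\cdot)$ depend only on $n$. Thus
$\Kh-1$ is quadratic in the deviation from conformality, whereas $K-1$ is linear.
With $a\wedge b=a\otimes b-b\otimes a$, let
\[
\Pi(\omega,X)=\frac{n}{n-1}(X\omega\cdot\omega)\,I+n\,(X\omega)\wedge\omega,
\qquad
\Theta(r)=\fint_{S^{n-1}}\Pi\bigl(\omega,M(r\omega)\bigr)\,d\omega .
\]
The function $\Theta$ is bounded and takes values in the Lie algebra $\co$ of $\CO$,
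which is spanned by $I$ and the skew-symmetric matrices. Hence the problem
\begin{equation}\label{eq:ode}
rY'(r)=Y(r)\Theta(r),\quad 0<r<1,\qquad Y(1)=I,
\end{equation}
has a unique locally Lipschitz solution, and $Y(r)\in\CO$.

In Section~\ref{s:asymp}, we prove the following asymptotic formula.

\begin{theorem}\label{t:asymp}
Suppose that $f\in\F(B_1)$ and
\begin{equation}\label{eq:square}
\int_{B_1}\frac{\Kh(x)-1}{|x|^n}\,dx<\infty .
\end{equation}
Then there is a matrix $A\in\CO$ such that
\begin{equation}\label{eq:asymp}
f(x)=f(0)+A\,Y(|x|)\bigl(x+o(|x|)\bigr)\quad\text{as } x\to0 .
\end{equation}
In particular, $f$ is conformal at $0$ if and only if $Y(r)$ tends to an
invertible matrix as $r\to0$.
\end{theorem}

\noindent
For $n=2$ the group $\CO$ is commutative, so $Y$ converges to an invertible matrix exactly when
$\int_0^1\Theta(r)\,dr/r$ converges as an improper integral. This corresponds to the planar condition of
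Gutlyanskii and Martio \cite{GM}; see also Shishikura \cite{S}. We show in
Section~\ref{s:example} that convergence of this integral is not sufficient when
$n\ge3$. Theorem~\ref{t:asymp} may also be compared with the work of Maz'ya and
McOwen \cite{MMc}, where a dynamical system governs the differentiability of solutions
to linear elliptic equations with square Dini coefficients.

In Section~\ref{s:local}, we apply our estimates along a submanifold.

\begin{theorem}\label{t:sphere}
Let $f\in\F(\Omega)$, let $\Sigma\subset\Omega$ be a compact $C^2$-submanifold
without boundary of dimension $d$, $1\le d<n$, and put
\[
\Lambda(t)=\esssup\{K(x)-1: x\in\Omega,\ \dist(x,\Sigma)<t\}.
\]
\begin{enumerate}
\item[{\rm(i)}] The Hausdorff dimension of $f(\Sigma)$ is at most $d+C\Lambda(0+)^2$.
\item[{\rm(ii)}] If $\int_0^{t_0}\Lambda(t)^2\,dt/t<\infty$ for some $t_0>0$, then
$f|_\Sigma\in W^{1,p}(\Sigma)$ for all $p<\infty$, and $f(\Sigma)$ is
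$d$-rectifiable and has finite $d$-dimensional measure.
\end{enumerate}
\end{theorem}

\noindent
For $K$-quasispheres with $K$ near $1$, Prause \cite{P}, building on Mattila and
Vuorinen \cite{MV}, bounded the dimension by $n-1+C(K-1)^2\log^2(1/(K-1))$.
Badger, Gill, Rohde, and Toro \cite{BGRT} proved rectifiability when
$(\Lambda\log(1/\Lambda))^2$ satisfies the Dini condition.
Theorem~\ref{t:sphere} removes both logarithms and reaches the orders known in
the plane; see Becker and Pommerenke \cite{BP} and Carleson \cite{C}.

The method is taken from the study by Kozlov, Thim, and Turesson \cite{KTT} of the
single layer potential near a point of a Lipschitz surface. They measure
functions one scale at a time. They replace the flat model by one adapted to the
surface, so that the remainder is quadratic in the local Lipschitz constant, and they
sum the remainder over all scales with a positive linear majorant. Here the adapted
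model is a similarity that changes with the scale, the quadratic remainder is
found in Lemma~\ref{l:quad}, and the majorant is given in Lemma~\ref{l:major}.
As $f$ is given, we do not need their fixed point theorem. The one-step estimate in
Section~\ref{s:excess} follows the blow-up scheme of Evans \cite{E} and is related
to the stability theorems in \cite{R} and \cite{FZ}. The idea of passing to the inverse
mapping, which turns $\int\Kh\,dx$ into an energy, comes from \cite{AIMO}.

\section{Properties of the Conformal Deficit}

\subsection{The Linearized Operator on \boldmath{$\R^n$}}

For a matrix $X$ and a vector field $v$, put
\[
\Sy X=\frac{X+X^T}{2}-\frac{\tr X}{n}I,\qquad \Sy v=\Sy(Dv),\qquad
\De(X)=|X|^n-\det X .
\]
Then $X-\Sy X$ is the orthogonal projection of $X$ onto $\co$. The \emph{deficit}
$\De(X)$ is nonnegative, and it vanishes only on $\CO\cup\{0\}$. For $A\in\CO$ we have
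$|AX|=|XA|=|A||X|$ and $\De(XA)=\De(X)\det A$.

We use the following classical facts; see \cite{HK,IM,R}.
\begin{enumerate}
\item[(F1)] A distributional solution of $\Sy w=0$ in a ball is a polynomial of
degree at most $2$.
\item[(F2)] (The Liouville theorem of Gehring and Reshetnyak.) If
$u\in W^{1,n}_{\mathrm{loc}}(\R^n;\R^n)$ is nonconstant and $\De(Du)=0$ almost
everywhere, then $u$ is affine and $Du\in\CO$.
\item[(F3)] If $u_j\rightharpoonup u$ in $W^{1,n}_{\mathrm{loc}}$, then
$\det Du_j\to\det Du$ as distributions.
\item[(F4)] A homeomorphism $u\in W^{1,n}_{\mathrm{loc}}$ is differentiable almost
everywhere, maps null sets to null sets, and obeys the change of variables
formula. For balls $B(z,s)\subset B(z,R)$ in its domain,
\[
\bigl(\diam u(B(z,s))\bigr)^n\log(R/s)\le C\int_{B(z,R)}|Du|^n .
\]
\end{enumerate}

The next lemma shows that the mean conformal part of the derivative,
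\[
\ell_r(v)=\fint_{B_r}(Dv-\Sy v),
\]
changes with $r$ at a rate determined by $\Sy v$ alone.

\begin{lemma}\label{l:moment}
If $v\in W^{1,1}(B_1;\R^n)$, then for almost every $r\in(0,1)$,
\[
r\frac{d}{dr}\ell_r(v)=\fint_{S^{n-1}}\Pi\bigl(\omega,\Sy v(r\omega)\bigr)\,d\omega .
\]
\end{lemma}

\begin{proof}
By density, it is enough to consider smooth $v$. In this proof, $\fint$ without a
subscript is the mean over $\omega\in S^{n-1}$, with $v$ and $Dv$ evaluated at $r\omega$.
The divergence theorem gives $\ell_r(v)=\alpha(r)I+\beta(r)$, where
\[
\alpha=\frac1n\fint_{B_r}\dv v=\frac1r\fint v\cdot\omega,\qquad
\beta=\frac{n}{2r}\fint v\wedge\omega .
\]
The two expressions for $\alpha$ yield $r\alpha'=\fint\dv v-n\alpha$ and
$r\alpha'=\fint Dv\,\omega\cdot\omega-\alpha$. Eliminating $\alpha$, we get
$(n-1)r\alpha'=n\fint(\Sy v)\omega\cdot\omega$.

Next, $r\beta'=\frac n2\fint(Dv\,\omega)\wedge\omega-\beta$. The function
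$q(x)=v(x)\cdot x$ has gradient $Dv^Tx+v$, and $\fint\nabla q\wedge\omega=0$ by the
divergence theorem. Hence $-\beta=\frac n2\fint(Dv^T\omega)\wedge\omega$, and so
$r\beta'=n\fint((\Sy v)\omega)\wedge\omega$.
\end{proof}

\subsection{Approximation of \boldmath{$\De$}}

For a matrix or vector $X$, let $V(X)=|X|^2+|X|^n$. Taylor expansion gives
$\De(I+X)=n|\Sy X|^2+O(|X|^3)$ for $|X|\le1$. Consequently,
\begin{equation}\label{eq:SD}
|\Sy X|\le C\bigl(\De(I+X)^{1/2}+|X|^{3/2}\bigr)\quad\text{for every } X .
\end{equation}
For $u\in W^{1,n}(B_1;\R^n)$, we always write $u(z)=z+v(z)$, and we define the \emph{excess}
\[
E(u)=\int_{B_1}V(Dv)\,dz .
\]

\begin{lemma}\label{l:cacc}
If $u\in W^{1,n}(B_2;\R^n)$ and $b\in\R^n$, then
\[
E(u)\le C\int_{B_2}\De(Du)\,dz+C\int_{B_2}V(v-b)\,dz .
\]
\end{lemma}

\begin{proof}
The function $W(X)=|I+X|^n-1-\tr X$ is strictly convex and has a nondegenerate minimum
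$W(0)=0$. Moreover, $W(X)/|X|^n\to1$ at infinity. Thus $V\le CW$. We also have
\[
W(X)=\De(I+X)+\sum_{j=2}^n\mu_j(X),
\]
where $\mu_j(X)$ is the sum of the principal minors of order $j$. Take
$\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$. Each minor
of $Dv$ is a divergence, so integration by parts gives
\[
\biggl|\int\zeta^n\mu_j(Dv)\biggr|\le C\int\zeta^{n-1}|v-b|\,\bigl(|Dv|+|Dv|^{n-1}\bigr).
\]
By Young's inequality, the right-hand side is at most
$\epsilon\int\zeta^nV(Dv)+C_\epsilon\int_{B_2}V(v-b)$. For small $\epsilon$, the
first term is absorbed by $\int\zeta^nW(Dv)$.
\end{proof}

\subsection{Estimate of the Excess}\label{s:excess}

\begin{lemma}\label{l:sup}
For every $\tau>0$ there is an $\epsilon>0$ with the following property. If
$u\in W^{1,n}(B_1;\R^n)$ is a homeomorphism onto its image, $u(0)=0$, and
$E(u)\le\epsilon$, then $|v|\le\tau$ on $\overline{B}_{1/2}$.
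\end{lemma}

\begin{proof}
By (F4), a sequence of such mappings with $E(u_j)\to0$ is equicontinuous on
compact subsets of $B_1$. Every limit of a subsequence has derivative $I$ and fixes
the origin, so it is the identity.
\end{proof}

\begin{lemma}\label{l:decay}
There are constants $\epsilon_1>0$ and $\theta\in(0,1/8]$, depending only on $n$,
such that $1/\theta$ is an integer and the following holds. If
$u\in W^{1,n}(B_1;\R^n)$ and $E(u)\le\epsilon_1$, then there is a $P\in\co$ with
$|P|\le CE(u)^{1/2}$ and $\|e^{\pm P}\|\le2$ for which the mapping
$u^*(z)=\theta^{-1}u(\theta e^{-P}z)$ satisfies
\[
E(u^*)\le\frac14E(u)+C\int_{B_{1/2}}\De(Du)\,dz .
\]
\end{lemma}

\begin{proof}
By (F1), there is a constant $C_0$ such that every solution of $\Sy w=0$ in
$B_{1/2}$ with $\int_{B_{1/2}}|Dw|^2\le1$ satisfies
\begin{equation}\label{eq:killing}
|Dw(0)|\le C_0,\qquad |w(y)-w(0)-Dw(0)y|\le C_0|y|^2 .
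\end{equation}
Put $\gamma(u)=\int_{B_{1/2}}\De(Du)$. We claim that, for a suitable $\theta$, there
is an $\epsilon_1>0$ such that $E(u^*)\le E(u)/4$ for some $P\in\co$ with
$|P|\le C_0E(u)^{1/2}$ whenever
\[
0<E(u)\le\epsilon_1\quad\text{and}\quad\gamma(u)\le\epsilon_1E(u).
\]
This will prove the lemma. Indeed, in the remaining cases
$E(u)\le\gamma(u)/\epsilon_1$, and the choice $P=0$ gives $E(u^*)\le\theta^{-n}E(u)$.
The bound for $e^{\pm P}$ holds once $\epsilon_1$ is small.

Fix $\theta$ and suppose that the claim fails. Then there are counterexamples $u_j$
with $E_j=E(u_j)\to0$ and $\gamma(u_j)/E_j\to0$. Let $\bar v_j$ be the mean of
$v_j$ over $B_1$, and put $w_j=E_j^{-1/2}(v_j-\bar v_j)$. Along a subsequence,
$w_j\to w$ weakly in $W^{1,2}(B_1)$ and strongly in $L^2(B_1)$. By \eqref{eq:SD},
\[
\int_{B_{1/2}}|\Sy w_j|\le CE_j^{-1/2}\bigl(\gamma(u_j)^{1/2}+E_j^{3/4}\bigr)\to0 .
\]
Thus $\Sy w=0$ in $B_{1/2}$, and $w$ satisfies \eqref{eq:killing}. The functions
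$E_j^{-1/n}(v_j-\bar v_j)$ are bounded in $W^{1,n}(B_1)$, and they tend to zero in
$L^2$ because $n>2$. By Rellich's theorem,
\begin{equation}\label{eq:Ln}
\int_{B_1}|v_j-\bar v_j|^n=o(E_j).
\end{equation}

Choose $P_j=E_j^{1/2}Dw(0)\in\co$ and
$b_j=\theta^{-1}(\bar v_j+E_j^{1/2}w(0))$. For large $j$ and $z\in B_2$, the point
$y=\theta e^{-P_j}z$ lies in $B_{1/2}$, and
\[
u_j^*(z)-z-b_j=\theta^{-1}E_j^{1/2}\bigl(w_j(y)-w(0)-Dw(0)y\bigr)+O(E_j).
\]
It follows from \eqref{eq:killing} and \eqref{eq:Ln} that
\[
\limsup_{j\to\infty}E_j^{-1}\int_{B_2}V\bigl(u_j^*(z)-z-b_j\bigr)\,dz\le C\theta^2,
\]
with $C$ independent of $\theta$. Furthermore,
$\int_{B_2}\De(Du_j^*)\le\theta^{-n}\gamma(u_j)=o(E_j)$. Lemma~\ref{l:cacc} now gives
$\limsup E(u_j^*)/E_j\le C\theta^2$. This is a contradiction if $\theta$ was chosen
so that $C\theta^2<1/4$.
\end{proof}

\section{Reduction to a Linear Recursion}

\subsection{The Rescaled Inverse}

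Let $f\in\F(\Omega)$ and $g=f^{-1}$. For a ball $B(\xi,r)\subset\Omega$, put
\[
\delta(\xi,r)=r^{-n}\int_{B(\xi,r)}(\Kh-1)\,dx .
\]
A triple $(\xi,r,A)$ with $A\in\CO$ is called \emph{admissible} if
$B(\xi,r)\subset\Omega$ and $f(\xi)+rA\overline{B}_1\subset f(\Omega)$. We associate
with it the mapping
\[
u(z)=u_{\xi,r,A}(z)=r^{-1}\bigl(g(f(\xi)+rAz)-\xi\bigr),\qquad z\in B_1,
\]
which fixes the origin. At the point $x=\xi+ru(z)$ we have
\begin{equation}\label{eq:inverse}
f(x)=f(\xi)+A(x-\xi)-rAv(z),\qquad Df(x)=A\,Du(z)^{-1},
\end{equation}
the second identity for almost every $z$. In particular,
$\De(Du(z))=(\Kh(x)-1)\det Du(z)$. Hence, for measurable $U\subset B_1$,
\begin{equation}\label{eq:cov}
\int_U\De(Du)\,dz=\int_{u(U)}\bigl(\Kh(\xi+ry)-1\bigr)\,dy .
\end{equation}
If $|v|\le1/4$ on $\overline{B}_{1/2}$, then the homotopy invariance of the degree shows that
\begin{equation}\label{eq:incl}
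B_{1/4}\subset u(B_{1/2})\subset B_{3/4},
\end{equation}
and \eqref{eq:cov} gives $\int_{B_{1/2}}\De(Du)\le\delta(\xi,r)$.

\subsection{Existence of a Starting Scale}

\begin{lemma}\label{l:start}
For every $\epsilon>0$ there is an $\eta=\eta(n,\epsilon)\in(0,1)$ with the following
property. If $\overline{B}(\xi,r/\eta)\subset\Omega$ and $\delta(\xi,s)\le\eta$ for
$0<s\le r/\eta$, then there is an admissible triple $(\xi,r,A)$ with
$E(u_{\xi,r,A})\le\epsilon$.
\end{lemma}

\begin{proof}
After translations and dilations, we may assume that $\xi=f(\xi)=0$ and $r=1$. Let
$l(s)=\min_{|x|=s}|f(x)|$, so that $B_{l(s)}\subset f(B_s)$. We first show that there
is a constant $L=L(n)\ge e$ such that
\begin{equation}\label{eq:doubling}
l(Ls)\ge2\,l(s)\quad\text{if } Ls\le1/\eta .
\end{equation}
Put $T=\log L$, and define $\psi=\min\{T,\log^+(|g|/s)\}$ in $f(\Omega)$ and $\psi=T$
elsewhere. This continuous function vanishes on $B_{l(s)}$. Since $\delta\le1$,
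\[
\int_{\R^n}|\nabla\psi|^n\,dy\le C\int_{s<|x|<Ls}\frac{\Kh(x)}{|x|^n}\,dx\le CT .
\]
To prove \eqref{eq:doubling}, we may multiply $f$ by a constant so that $l(s)=1$. Poincar\'e's
inequality then gives $\|\psi\|_{W^{1,n}(B_3)}^n\le CT$. Suppose that $l(Ls)<2$. The
complement of $f(B_{Ls})$ is connected and unbounded, so it meets every sphere $|y|=t$ with
$2<t<3$. The maximum of $\psi$ on each of these spheres is therefore $T$. Applying Sobolev's
inequality on the spheres, which have dimension $n-1$, and integrating in $t$, we get $T^n\le CT$.
This is impossible for large $L$, and \eqref{eq:doubling} follows.

Suppose now that the lemma fails for some $\epsilon$. Let $f_j$ be a counterexample for
$\eta=1/j$, normalized by $l(1)=1$, and let $g_j$ be its inverse. Then
$\max_{\overline{B}_1}|g_j|=1$. For fixed $i$ and large $j$, inequality \eqref{eq:doubling} shows
that $g_j$ is defined on $B_{2^i}$ and maps this ball into $B_{L^i}$. By a change of variables,
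\[
\int_{B_{2^i}}|Dg_j|^n\le CL^{in},\qquad \int_{B_{2^i}}\De(Dg_j)\le L^{in}/j .
\]
By (F4), a subsequence converges locally uniformly, and weakly in
$W^{1,n}_{\mathrm{loc}}(\R^n)$, to a mapping $G$ with $G(0)=0$ and
$\max_{\overline{B}_1}|G|=1$. By (F3) and the convexity of $|\cdot|^n$, we have
$\De(DG)=0$. Thus (F2) shows that $G\in\mathrm{SO}(n)$. The mappings $g_j\circ G^{-1}$
tend to the identity uniformly on $B_2$, so their excess tends to zero by
Lemma~\ref{l:cacc}. The triple $(0,1,G^{-1})$ then has the required property for large $j$, which is a
contradiction.
\end{proof}

\subsection{Construction of the Majorant}

Given $r_0$, we put $r_k=\theta^kr_0$. For admissible triples $(\xi,r_k,A_k)$, we write
\[
u_k=u_{\xi,r_k,A_k},\qquad E_k=E(u_k),\qquad \delta_k=\delta(\xi,r_k),\qquad
b_k=\fint_{B_1}v_k .
\]

\begin{lemma}\label{l:major}
There is a constant $\epsilon_*=\epsilon_*(n)\in(0,1)$ with the following property.
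Suppose that $(\xi,r_0,A_0)$ is admissible, that $E_0\le\epsilon_*$, and that
$\delta(\xi,s)\le\epsilon_*$ for $0<s\le r_0$. Then there are admissible triples
$(\xi,r_k,A_k)$, $k\ge1$, such that for all $k\ge0$,
\begin{enumerate}
\item[{\rm(i)}] $A_{k+1}=A_ke^{-P_k}$, where $P_k\in\co$, $|P_k|\le CE_k^{1/2}$, and
$\|e^{\pm P_k}\|\le2$;
\item[{\rm(ii)}] $|v_k|\le1/4$ on $\overline{B}_{1/2}$;
\item[{\rm(iii)}] $E_k\le4^{-k}E_0+C\sum_{0\le j<k}4^{j-k}\delta_j$;
\item[{\rm(iv)}] $|b_k|\le C\sum_{j\ge k}\theta^{j-k}E_j^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\epsilon_2\le\epsilon_1$ be so small that Lemma~\ref{l:sup} applies with
$\tau=1/4$. Suppose that $E_k\le\epsilon_2$. Then (ii) holds, and hence
$\int_{B_{1/2}}\De(Du_k)\le\delta_k$. Take $P_k$ from Lemma~\ref{l:decay} and define
$A_{k+1}$ by (i). The new triple is admissible and $u_{k+1}=u_k^*$, so
\[
E_{k+1}\le\tfrac14E_k+C\delta_k .
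\]
If $\epsilon_*$ is small, this gives $E_{k+1}\le\epsilon_2$. Induction now
proves (i)--(iii).

The vector $\theta b_{k+1}$ is the mean of $v_k$ over $\theta e^{-P_k}B_1$, which is a ball
about the origin with radius at least $\theta/2$. Poincar\'e's inequality yields
$|b_k-\theta b_{k+1}|\le CE_k^{1/2}$. The sequence $b_k$ is bounded, by (ii) and the
same inequality. Iteration therefore proves (iv).
\end{proof}

\subsection{The Quadratic Remainder}

The bound in Lemma~\ref{l:major}(i) involves $E_k^{1/2}$, which need not be summable even
under \eqref{eq:TW}. We therefore correct $A_k$ and compute its increment up to an error of order $E_k$.

Fix a smooth decreasing function $h$ with $h(s)=1$ for $s\le1/8$ and $h(s)=0$ for
$s\ge1/4$. The function $\kappa(s)=h(s)-h(s/\theta)$ is supported in $[\theta/8,1/4]$.
For a locally absolutely continuous function $Z$, let
$\langle Z\rangle_\rho=-\int Z(\rho s)h'(s)\,ds$, which is an average of $Z$ over
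$[\rho/8,\rho/4]$. Integration by parts gives
\begin{equation}\label{eq:avg}
\langle Z\rangle_\rho-\langle Z\rangle_{\theta\rho}=\int\kappa(s/\rho)\,Z'(s)\,ds .
\end{equation}
Let $\ell(v)\in\co$ be the average $\langle\,\cdot\,\rangle_1$ of the function $s\mapsto\ell_s(v)$. Then
\[
\ell(v)=\int\chi\,(Dv-\Sy v)\,dz,
\]
where $\chi$ is a smooth function supported in $\overline{B}_{1/4}$ with
$\int\chi=1$. In particular, $|\ell(v)|\le CE(u)^{1/2}$.

\begin{lemma}\label{l:quad}
Let $\Omega=B_1$ and $\xi=0$ in Lemma~\ref{l:major}, and put
\[
\widehat A_k=A_ke^{-\ell(v_k)},\qquad
\Theta_k=\int\kappa(s/r_k)\,\Theta(s)\,\frac{ds}{s}.
\]
Then
\[
\widehat A_{k+1}=\widehat A_k\bigl(I-\Theta_k+O(E_k+E_{k+1}+|b_k|^2)\bigr).
\]
\end{lemma}

\begin{proof}
Expanding the exponentials, we obtain
\begin{equation}\label{eq:q1}
\widehat A_k^{-1}\widehat A_{k+1}=I+\ell(v_k)-P_k-\ell(v_{k+1})+O(E_k+E_{k+1}).
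\end{equation}
Let $w(z)=\theta^{-1}v_k(\theta z)$. Then $\|Dw\|_{L^1(B_1)}\le CE_k^{1/2}$ and
\[
Dv_{k+1}(z)=Dw(e^{-P_k}z)\,e^{-P_k}+e^{-P_k}-I .
\]
We integrate this identity against $\chi$ and change variables. Since
$\chi(e^{P_k}y)\det e^{P_k}-\chi(y)$ is $O(|P_k|)$ and vanishes outside $B_1$, it follows that
\begin{equation}\label{eq:q2}
\ell(v_{k+1})=\ell(w)-P_k+O(E_k).
\end{equation}
Define the kernel
\[
\Gamma(z)[X]=\frac{\kappa(|z|)}{|S^{n-1}|\,|z|^n}\,\Pi\Bigl(\frac z{|z|},X\Bigr).
\]
It is linear in $X$, smooth in $z$, and vanishes for $z\notin B_{1/4}$. Since
$\ell_s(w)=\ell_{\theta s}(v_k)$, Lemma~\ref{l:moment} and \eqref{eq:avg} give
\begin{equation}\label{eq:q3}
\ell(v_k)-\ell(w)=\int_{B_{1/2}}\Gamma(z)[\Sy v_k(z)]\,dz .
\end{equation}

It remains to compare this integral with $\Theta_k=\int\Gamma(y)[M(r_ky)]\,dy$.
By \eqref{eq:inverse} and \eqref{eq:incl}, the substitution $y=u_k(z)$ yields
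\[
\Theta_k=\int_{B_{1/2}}\Gamma(u_k(z))[F(Du_k(z))]\,dz,\qquad
F(X)=\frac{\det X}{2}\biggl(\frac{(X^{-1})^TX^{-1}}{|X^{-1}|^2}-I\biggr).
\]
We have $F(I+X)=-\Sy X+O(V(X))$ whenever $\det(I+X)>0$. For small $X$ this is Taylor's
formula, and for the other $X$ it follows from $|F(I+X)|\le C|I+X|^n$. As $\Gamma$ is
bounded and Lipschitz continuous in $z$, Poincar\'e's inequality shows that
\begin{equation}\label{eq:q4}
\begin{aligned}
\biggl|\Theta_k+\int_{B_{1/2}}\Gamma(z)[\Sy v_k(z)]\,dz\biggr|
&\le CE_k+C\int_{B_{1/2}}|v_k|\,|Dv_k|\,dz\\
&\le C\bigl(E_k+|b_k|^2\bigr).
\end{aligned}
\end{equation}
The lemma follows from \eqref{eq:q1}--\eqref{eq:q4}.
\end{proof}

\section{Proof of the Main Results}

\subsection{The Asymptotic Formula: Proof of Theorem~\ref{t:asymp}}\label{s:asymp}

Condition \eqref{eq:square} implies that $\delta(0,s)\to0$ as $s\to0$. By
Lemma~\ref{l:start}, the hypotheses of Lemma~\ref{l:major} hold with $\xi=0$ and some
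$r_0<1$. Moreover,
\[
\sum_k\delta_k=\int_{B_{r_0}}(\Kh(x)-1)\sum_{r_k>|x|}r_k^{-n}\,dx
\le C\int_{B_1}\frac{\Kh(x)-1}{|x|^n}\,dx<\infty .
\]
Part (iii) of Lemma~\ref{l:major} gives $\sum E_k<\infty$. Part (iv) and Young's
inequality for convolutions then give $\sum|b_k|^2<\infty$. Hence the numbers
\[
e_k=E_k+E_{k+1}+|b_k|^2+\delta_k
\]
have a finite sum.

We next show that the averages $\widehat Y_k=\langle Y\rangle_{r_k}$ obey the same recursion
as $\widehat A_k$. By \eqref{eq:compare} and the Cauchy--Schwarz inequality,
$\int_{\theta r_k/8}^{r_k}|\Theta(s)|\,ds/s\le C\delta_k^{1/2}$. Thus
$\Theta_k=O(\delta_k^{1/2})$, and \eqref{eq:ode} implies that
\begin{equation}\label{eq:slow}
Y(s)=Y(r_k)\bigl(I+O(\delta_k^{1/2})\bigr),\qquad \theta r_k/8\le s\le r_k .
\end{equation}
The same relation holds with $\widehat Y_k$ in place of $Y(s)$. For large $k$, the matrix
$\widehat Y_k$ is therefore invertible, and \eqref{eq:avg} yields
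\[
\widehat Y_{k+1}=\widehat Y_k-\int\kappa(s/r_k)\,Y(s)\Theta(s)\,\frac{ds}s
=\widehat Y_k\bigl(I-\Theta_k+O(\delta_k)\bigr).
\]
We combine this with Lemma~\ref{l:quad}. Conjugation by $\widehat A_k\in\CO$ preserves norms, so
\[
\widehat A_{k+1}\widehat Y_{k+1}^{-1}
=\widehat A_k\bigl(I+O(e_k)\bigr)\widehat Y_k^{-1}
=\bigl(I+O(e_k)\bigr)\widehat A_k\widehat Y_k^{-1}.
\]
Since $\sum e_k<\infty$, the matrices $\widehat A_k\widehat Y_k^{-1}$ converge to an invertible
matrix $A$. We have $\ell(v_k)\to0$ and $\delta_k\to0$, so $A_kY(r_k)^{-1}\to A$ as well. In
particular, $A\in\CO$.

Let $\theta r_k/4\le|x|<r_k/4$. By \eqref{eq:incl}, $x=r_ku_k(z)$ for some
$z\in B_{1/2}$. Since $E_k\to0$, Lemma~\ref{l:sup} and \eqref{eq:inverse} show that
\[
f(x)-f(0)=A_k\bigl(x+o(|x|)\bigr).
\]
By \eqref{eq:slow}, $A_k=AY(|x|)(I+o(1))$, and \eqref{eq:asymp} follows.

If $Y(r)$ has an invertible limit, then this limit belongs to $\CO$, and \eqref{eq:asymp}
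shows that $f$ is conformal at $0$. Conversely, suppose that $f$ is conformal at $0$. Taking
norms in \eqref{eq:asymp}, we see that $Y$ is bounded. Hence
$AY(r)\omega=Df(0)\omega+o(1)$ for every $\omega\in S^{n-1}$, so
$Y(r)\to A^{-1}Df(0)$. \qed

\subsection{The Case of Summable \boldmath{$\Theta$}: Proof of Theorem~\ref{t:twb}}
\label{s:summable}

By \eqref{eq:compare}, condition \eqref{eq:TW} implies \eqref{eq:square}, and also that
\[
\int_0^1|\Theta(r)|\,\frac{dr}r\le C\int_{B_1}\frac{K(x)-1}{|x|^n}\,dx<\infty .
\]
Gronwall's inequality shows that $Y$ and $Y^{-1}$ are bounded. Then $Y'$ is integrable
by \eqref{eq:ode}, so $Y$ has an invertible limit at $0$. Theorem~\ref{t:asymp} completes the proof. \qed

\subsection{Example: Rotations That Do Not Commute}\label{s:example}

We construct a bi-Lipschitz mapping that satisfies \eqref{eq:square} and for which
$\int_0^1\Theta(r)\,dr/r$ converges, but which is not differentiable at $0$.

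Choose skew-symmetric matrices $J_1$ and $J_2$ with $J=J_1J_2-J_2J_1\ne0$. This is possible
since $n\ge3$. Divide $[0,\infty)$ into consecutive blocks of lengths $4j$, $j=1,2,\ldots$.
On the four quarters of the $j$th block, let $Z(t)$ be equal to $j^{-3/2}$ times $J_1$, $J_2$,
$-J_1$, and $-J_2$, respectively. Then
\[
\int_0^\infty|Z|^2\,dt<\infty,\qquad \lim_{T\to\infty}\int_0^TZ\,dt=0 .
\]
Let $R'=RZ$ and $R(0)=I$. Put $f(x)=R(t)x$, where $t=\log(1/|x|)$, and $f(0)=0$. This is a
bi-Lipschitz mapping of $B_1$ onto itself, and $Df=R\,(I-(Z\omega)\otimes\omega)$ with
$\omega=x/|x|$. A direct calculation gives $\Kh-1=O(|Z|^2)$ and $\Theta=-Z+O(|Z|^2)$, so
both integrals converge.

Over the $j$th block, $R$ is multiplied on the right by
\[
e^{aJ_1}e^{aJ_2}e^{-aJ_1}e^{-aJ_2}=e^{J/j}\bigl(I+O(j^{-3/2})\bigr),\qquad a=j^{-1/2}.
\]
Let $R_j$ be the value of $R$ at the end of this block, and let $s_j=\sum_{i\le j}1/i$. It
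follows that $R_je^{-s_jJ}$ converges. Since $s_j\to\infty$ and $s_{j+1}-s_j\to0$, the rotations
$e^{s_jJ}$ have no limit. Thus $R(t)$ has no limit, and $f$ is not differentiable at $0$.

\section{Local Estimates near a Submanifold}\label{s:local}

Let $f$, $\Sigma$, and $\Lambda$ be as in Theorem~\ref{t:sphere}. With $r_k=\theta^kr_0$, put
\[
\sigma_k^2=4^{-k}+\sum_{j=0}^k4^{j-k}\Lambda(r_j)^2 .
\]
We begin with a uniform estimate that is linear in $\sigma_k$. It is in the spirit of
Reshetnyak's stability theorem \cite{R}, with similarities in place of M\"obius transformations.

\begin{lemma}\label{l:flat}
There is a constant $\Lambda_*=\Lambda_*(n)\in(0,1)$ such that the following holds if
$\Lambda(0+)<\Lambda_*$ and $r_0$ is sufficiently small. For every $\xi\in\Sigma$ and $k\ge0$,
there is an $A_k\in\CO$ with
\[
|f(x)-f(\xi)-A_k(x-\xi)|\le C\sigma_k|A_k|\,r_k\quad\text{for } |x-\xi|<r_k/4 .
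\]
\end{lemma}

\begin{proof}
Suppose that $\Lambda(t)\le1$. By \eqref{eq:compare}, $\delta\le C\Lambda(t)^2$ for every ball in $\Omega$ that lies
in the $t$-neighbourhood of $\Sigma$. Hence, if $\Lambda_*$ and $r_0$ are small,
Lemma~\ref{l:start} provides for each $\xi\in\Sigma$ a triple $(\xi,r_0,A_0)$ with
$E_0\le4^{-n-1}\epsilon_*$, and Lemma~\ref{l:major} applies. Decreasing $\Lambda_*$ if necessary, we get
\[
E_k\le\min\{C\sigma_k^2,\ 4^{-n}\epsilon_*\},\qquad k\ge0 .
\]

Fix $k$ and $z_0\in\overline{B}_{1/2}$, and let $\xi'=\xi+r_ku_k(z_0)$. The triple
$(\xi',r_k/4,A_k)$ is admissible, and $B(\xi',r_k/4)\subset B(\xi,r_k)$. The associated mapping is
\[
z\mapsto4\bigl(u_k(z_0+z/4)-u_k(z_0)\bigr),
\]
and its excess is at most $4^nE_k$. We apply Lemma~\ref{l:major} to this triple. By (iii), the
excess is at most $C\sigma_k^2$ at every step. Part (iv) therefore gives
\[
\biggl|\fint_{B(z_0,1/4)}v_k-v_k(z_0)\biggr|\le C\sigma_k .
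\]
By Poincar\'e's inequality, $|v_k(z_0)-b_k|\le C\sigma_k$. This holds in particular for $z_0=0$,
where $v_k$ vanishes. Thus $|v_k|\le C\sigma_k$ on $\overline{B}_{1/2}$, and the lemma follows from
\eqref{eq:inverse} and \eqref{eq:incl}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:sphere}}

We use a martingale argument of the kind familiar from the planar theory. We may
assume that $\Lambda(0+)$ is smaller than any prescribed constant depending on $n$.
Otherwise (i) is trivial for large $C$, and the hypothesis of (ii) fails.

For small $r_0$, the manifold $\Sigma$ is covered by finitely many sets $\Psi(Q_0)$ of the following
kind. The set $Q_0\subset\R^d$ is a closed cube with side $r_0/(8\sqrt d)$, and $\Psi$ is a
$C^2$-chart with $|y|/2\le|D\Psi\,y|\le2|y|$ and $r_0\|D^2\Psi\|\le1$. We may also require that the
images of the open cubes cover $\Sigma$. It is enough to consider one mapping $\varphi=f\circ\Psi$.

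Divide $Q_0$ into the family $\mathcal Q_k$ of $\theta^{-kd}$ equal cubes, and put
\[
m_Q=\frac1{|Q|}\int_{\partial Q}\varphi\otimes\nu\,dS,\qquad Q\in\mathcal Q_k,
\]
where $\nu$ is the outward normal. Then $m_Q$ is the mean of $m_{Q'}$ over the children
$Q'\in\mathcal Q_{k+1}$ of $Q$. We use the Euclidean norm for these $n\times d$ matrices.

Let $y_Q$ be the centre of $Q\in\mathcal Q_k$. Lemma~\ref{l:flat} with $\xi=\Psi(y_Q)$,
Taylor's formula for $\Psi$, and the inequality $\theta^k\le\sigma_k$ give
\[
|\varphi(y)-\varphi(y_Q)-A_kD\Psi(y_Q)(y-y_Q)|\le C\sigma_k|A_k|\,r_k,\qquad y\in Q .
\]
Hence $m_Q$ and every $m_{Q'}$ differ from $A_kD\Psi(y_Q)$ by at most $C\sigma_k|A_k|$. Since
$\limsup\sigma_k^2\le\frac43\Lambda(0+)^2$ is small, we obtain for all large $k$ that
\begin{equation}\label{eq:mart}
|m_{Q'}-m_Q|\le C\sigma_k|m_Q|\le\tfrac12|m_Q|,\qquad \diam\varphi(Q)\le C|m_Q|\,r_k .
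\end{equation}
Let $S_k(p)=\sum_{Q\in\mathcal Q_k}|m_Q|^p|Q|$, where $p\ge1$. We expand $|m_{Q'}|^p$ about $m_Q$
and sum over the children of $Q$. The linear terms cancel, so \eqref{eq:mart} implies that
\begin{equation}\label{eq:Sk}
S_{k+1}(p)\le(1+C_p\sigma_k^2)\,S_k(p)
\end{equation}
for large $k$. Here $C_p$ depends only on $n$ and $p$, and $C_p\le C$ for $1\le p\le n$.

Let $d<p\le n$. By \eqref{eq:mart},
\[
\sum_{Q\in\mathcal Q_k}(\diam\varphi(Q))^p\le Cr_k^{p-d}S_k(p).
\]
By \eqref{eq:Sk}, the right-hand side tends to zero if
$(p-d)\log(1/\theta)>\frac43C_p\Lambda(0+)^2$. This proves (i).

Under the hypothesis of (ii), we have $\sum\sigma_k^2<\infty$ because $\Lambda$ is increasing. Let
$m_k$ be the function equal to $m_Q$ on each $Q\in\mathcal Q_k$. By \eqref{eq:Sk}, the sequence
$m_k$ is bounded in $L^p(Q_0)$ for every $p<\infty$. If $\zeta$ is a test function supported in the
interior of $Q_0$, then
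\[
\int\zeta\,m_k\,dy=\sum_{Q\in\mathcal Q_k}\zeta(y_Q)\int_{\partial Q}\varphi\otimes\nu\,dS+o(1).
\]
When the two contributions from each face are combined, the sum becomes a Riemann sum for
$-\int\varphi\otimes\nabla\zeta\,dy$. Since $\varphi$ is continuous, $m_k\to D\varphi$ as distributions.
Thus $\varphi\in W^{1,p}(Q_0)$ for every $p<\infty$.

Finally, a continuous mapping in $W^{1,p}(Q_0)$ with $p>d$ is differentiable almost everywhere,
sends null sets to sets of zero $d$-dimensional measure, and satisfies the area formula; see
\cite{MM}. Hence $\varphi(Q_0)$ is $d$-rectifiable, and its measure is at most
$C\int_{Q_0}|D\varphi|^d\,dy<\infty$. This proves (ii). \qed

\begin{thebibliography}{99}

\bibitem{AIMO} K.~Astala, T.~Iwaniec, G.~J.~Martin, and J.~Onninen,
\emph{Extremal mappings of finite distortion},
Proc. London Math. Soc. (3) \textbf{91} (2005), 655--702.

\bibitem{BGRT} M.~Badger, J.~T.~Gill, S.~Rohde, and T.~Toro,
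\emph{Quasisymmetry and rectifiability of quasispheres},
Trans. Amer. Math. Soc. \textbf{366} (2014), 1413--1431.

\bibitem{BP} J.~Becker and Ch.~Pommerenke,
\emph{On the Hausdorff dimension of quasicircles},
Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{12} (1987), 329--333.

\bibitem{B} P.~P.~Belinskii,
\emph{Behaviour of a quasiconformal mapping at an isolated singular point} (Russian),
L'vov. Gos. Univ. Uchen. Zap. \textbf{29} (1954), 58--70.

\bibitem{BGMV} C.~J.~Bishop, V.~Ya.~Gutlyanskii, O.~Martio, and M.~Vuorinen,
\emph{On conformal dilatation in space},
Int. J. Math. Math. Sci. (2003), no.~22, 1397--1420.

\bibitem{C} L.~Carleson,
\emph{On mappings, conformal at the boundary},
J. Analyse Math. \textbf{19} (1967), 1--13.

\bibitem{E} L.~C.~Evans,
\emph{Quasiconvexity and partial regularity in the calculus of variations},
Arch. Rational Mech. Anal. \textbf{95} (1986), 227--252.

\bibitem{FZ} D.~Faraco and X.~Zhong,
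\emph{Geometric rigidity of conformal matrices},
Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{4} (2005), 557--585.

\bibitem{GM} V.~Ya.~Gutlyanskii and O.~Martio,
\emph{Conformality of a quasiconformal mapping at a point},
J. Anal. Math. \textbf{91} (2003), 179--192.

\bibitem{GMRV} V.~Ya.~Gutlyanskii, O.~Martio, V.~I.~Ryazanov, and M.~Vuorinen,
\emph{On local injectivity and asymptotic linearity of quasiregular mappings},
Studia Math. \textbf{128} (1998), 243--271.

\bibitem{HK} S.~Hencl and P.~Koskela,
\emph{Lectures on Mappings of Finite Distortion},
Lecture Notes in Math. 2096, Springer, 2014.

\bibitem{IM} T.~Iwaniec and G.~Martin,
\emph{Geometric Function Theory and Non-linear Analysis},
Oxford University Press, 2001.

\bibitem{KTT} V.~Kozlov, J.~Thim, and B.~O.~Turesson,
\emph{Single layer potentials on surfaces with small Lipschitz constant},
arXiv preprint, December 2012.

\bibitem{L} O.~Lehto,
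\emph{On the differentiability of quasiconformal mappings with prescribed complex dilatation},
Ann. Acad. Sci. Fenn. Ser. A I \textbf{275} (1960).

\bibitem{MM} M.~Marcus and V.~J.~Mizel,
\emph{Transformations by functions in Sobolev spaces and lower semicontinuity for parametric
variational problems}, Bull. Amer. Math. Soc. \textbf{79} (1973), 790--795.

\bibitem{MV} P.~Mattila and M.~Vuorinen,
\emph{Linear approximation property, Minkowski dimension, and quasiconformal spheres},
J. London Math. Soc. (2) \textbf{42} (1990), 249--266.

\bibitem{MMc} V.~Maz'ya and R.~McOwen,
\emph{Differentiability of solutions to second-order elliptic equations via dynamical systems},
J. Differential Equations \textbf{250} (2011), 1137--1168.

\bibitem{P} I.~Prause,
\emph{Flatness properties of quasispheres},
Comput. Methods Funct. Theory \textbf{7} (2007), 527--541.

\bibitem{R} Yu.~G.~Reshetnyak,
\emph{Stability Theorems in Geometry and Analysis}, Kluwer, 1994.

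\bibitem{S} M.~Shishikura,
\emph{Conformality of quasiconformal mappings at a point, revisited},
Ann. Acad. Sci. Fenn. Math. \textbf{43} (2018), 981--990.

\bibitem{T} O.~Teichm\"uller,
\emph{Untersuchungen \"uber konforme und quasikonforme Abbildung},
Deutsche Math. \textbf{3} (1938), 621--678.

\bibitem{W} H.~Wittich,
\emph{Zum Beweis eines Satzes \"uber quasikonforme Abbildungen},
Math. Z. \textbf{51} (1948), 278--288.

\end{thebibliography}

\end{document}
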